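\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cL}{\mathcal L}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fP}{\mathfrak P}
\newcommand{\HT}{\operatorname{HT}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\ket}{\mathrm{k\acute et}}
\newcommand{\proet}{\mathrm{pro\acute et}}
\newcommand{\proket}{\mathrm{prok\acute et}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
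\numberwithin{equation}{section}

\begin{document}

\title{A Siu--Beauville theorem for $p$-adic analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a smooth $p$-adic rigid analytic variety which is Zariski open in a proper one. We prove that a surjection from $\pi_1(U)$ onto a non-abelian free pro-$p$ group, or onto a pro-$p$ surface group, either comes from topological coverings of the Berkovich space or is induced by a fibration over a hyperbolic curve. In contrast with the complex case, no K\"ahler hypothesis is needed, and nothing is assumed about the reduction. We deduce that the Siu--Beauville theorem holds for proper varieties with good or projective reduction. We also show that a smooth proper variety has a non-constant meromorphic function as soon as the special fiber of one of its formal models maps onto a curve of genus at least two.
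\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a complete discretely valued extension $K$ of $\Q_p$ with perfect residue field, and let $C$ be a completed algebraic closure of $K$. We write $\cO_C$ for its ring of integers, $\mathfrak m$ for the maximal ideal and $k$ for the residue field. An \emph{almost proper variety} is a smooth connected rigid analytic variety over $C$ which is Zariski open in a proper one.

\subsection{Background}

One of the main uses of complex Hodge theory is to produce holomorphic maps out of topological data. The model statement is due to Siu and Beauville.

\begin{thm}[\cite{Siu}, {\cite[Appendix]{Cat}}]
Let $g\geq2$. A compact K\"ahler manifold maps onto a curve of genus at least $g$ if and only if its fundamental group surjects onto that of a closed surface of genus $g$.
\end{thm}

Arapura \cite{Ara} extended this circle of ideas to Zariski open subsets of compact K\"ahler manifolds. A pro-$\ell$ version for algebraic varieties in characteristic zero, with applications to lifting problems, is given by van Dobben de Bruyn \cite{vDdB}. The K\"ahler condition enters through Hodge symmetry, which turns a topological class of degree one into a holomorphic form.

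For proper rigid analytic varieties, Scholze \cite{Sch} established the comparison theorems of $p$-adic Hodge theory with no K\"ahler condition. The logarithmic theory of Diao--Lan--Liu--Zhu \cite{DLLZ} and the degeneration theorems of Shao \cite{Shao} carry this over to almost proper varieties over $C$. Hodge symmetry, however, is lost already in degree one, as the Hopf surface shows. Hansen and Li \cite{HL} recovered it in degree one for varieties with projective reduction. They also measured its failure for varieties with a strictly semistable model, using the Picard variety of Hartl--L\"utkebohmert \cite{HaL}.

Little is known about the fundamental groups of non-algebraic proper varieties. Their finite generation is expected, and has been proved for the tame quotient by Achinger, H\"ubner, Lara and Stix \cite{AHLS}.

\subsection{The fibration theorem}

A \emph{curve group} is the maximal pro-$p$ quotient of the fundamental group of a hyperbolic algebraic curve over $C$. Thus it is either a free pro-$p$ group of finite rank at least two, or a pro-$p$ surface group of genus at least two.

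A continuous homomorphism from $\pi_1(U)$ to a profinite group is \emph{topological} if it kills the decomposition group of every point of the Berkovich space of $U$. By \cite[Theorem 3.4.1]{Ber93}, this means that the associated finite \'etale covers are covering spaces in the sense of topology.

Our main result says that such covers are the only obstruction to a fibration theorem.

\begin{thm}\label{main}
Let $U$ be an almost proper variety and $\varphi:\pi_1(U)\to F$ a continuous surjection onto a curve group. If $\varphi$ is not topological, then there are a hyperbolic algebraic curve $S$ and a surjective morphism $f:U\to S$ with connected general fiber such that $\varphi$ factors through $f_*:\pi_1(U)\to\pi_1(S)$.
\end{thm}

The hypothesis on $\varphi$ cannot be dropped (Remark \ref{schottky}). It does become unnecessary under the analogue of the K\"ahler condition proposed in \cite{HL}. We say that $U$ has \emph{projective reduction} if $U=(X_0-D_0)_C$, where $X_0$ is smooth and proper over a finite extension of $K$, $D_0$ is Zariski closed, and some formal model of $X_0$ has projective special fiber.

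\begin{thm}\label{mainproj}
If $U$ has projective reduction, the conclusion of Theorem \ref{main} holds for every continuous surjection of $\pi_1(U)$ onto a curve group.
\end{thm}

In the next statement, good reduction means that there is a smooth proper formal model. Its special fiber need not be projective.

\begin{cor}\label{SB}
Let $X$ be a smooth proper connected rigid analytic variety over $C$ with good or projective reduction, and let $g\geq2$. The following are equivalent:

(i) $X$ maps onto a smooth proper curve of genus at least $g$;

(ii) $\pi_1(X)$ surjects onto the pro-$p$ surface group of genus $g$;

(iii) $\pi_1(X)$ surjects onto the free pro-$p$ group of rank $g$.
\end{cor}

Theorem \ref{main} also produces meromorphic functions in characteristic zero from data in characteristic $p$. No polarization is required, and the model may be arbitrarily singular.

\begin{cor}\label{lift}
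Let $X$ be a smooth proper connected rigid analytic variety over $C$. Suppose that the special fiber of a formal model of $X$ maps onto a smooth projective connected curve $Z$ of genus at least two. Then $X$ has a non-constant meromorphic function. If $Z$ has $p$-rank $\sigma\geq2$, then $X$ maps onto a curve of genus at least $\sigma$.
\end{cor}

We do not treat free pro-$\ell$ quotients for $\ell\neq p$. We neither use nor prove the finite generation of $\pi_1(U)$.

\subsection{A substitute for Hodge symmetry}

Write $U=X-D$, with $X$ smooth and proper and $D$ a strictly normal crossing divisor. The Hodge--Tate map
$$\HT:H^1_{\et}(U,\Z_p)\to H^0(X,\Omega^1_X(\log D))$$
takes cup products to wedge products. If it were injective enough, the classical argument of Castelnuovo and de Franchis would apply. But it kills the classes that come from the special fiber, and $\varphi$ might supply only such classes. This is what happens in Corollary \ref{lift}.

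Theorem \ref{closure} takes over the role of complex conjugation. It enlarges a non-topological submodule of $\ker\HT$ to a submodule which carries a differential form, while preserving any closed condition on the associated line bundles. The reason behind it is that an abelian variety over $k$ containing $\mu_{p^\infty}$ must also contain $\Q_p/\Z_p$. The proof uses only the Picard scheme of an arbitrary formal model with reduced special fiber. It needs neither semistable reduction nor a rigid analytic Picard variety.

Two further ingredients are borrowed. The vanishing of cup products along a jump locus is the first-order argument of Green and Lazarsfeld \cite{GL}. The passage from line bundles to characters is due to Deninger--Werner \cite{DW} for algebraic varieties and to Heuer \cite{Heu} for rigid ones; we reprove it in the integral form that we need.

\subsection*{Notation and conventions}

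We fix compatible $p$-power roots of unity and omit Tate twists. Fundamental groups classify finite \'etale covers, and base points are suppressed. Homomorphisms and cocycles are continuous, and finite generation of profinite groups is meant topologically.

Formal models are flat and topologically of finite presentation over $\cO_C$. Any model of a smooth proper $X$ is dominated by one with reduced special fiber. The structure sheaf of such a model is the direct image of $\cO_X^+$.

A \emph{compactification} of an almost proper variety $U$ is a smooth proper $X\supset U$ such that $D=X-U$ is a strictly normal crossing divisor. We give it the log structure defined by $D$. Functorial resolution of singularities \cite{Tem18} is used freely.

\section{Characters and the Hodge--Tate map}

In this section we relate characters of the fundamental group to line bundles and differential forms. Let $U$ be an almost proper variety with compactification $(X,D)$.

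\subsection{Review of the logarithmic theory}

We rely on the following two results.

\begin{thm}[{\cite[Proposition 4.2.1, Theorems 4.6.1 and 6.2.1]{DLLZ}}]\label{dllz}
Finite \'etale covers of $U$ extend uniquely to finite Kummer \'etale covers of $X$. The groups $H^i_{\et}(U,\mathbb F_p)=H^i_{\ket}(X,\mathbb F_p)$ are finite, and
$$H^i_{\ket}(X,\mathbb F_p)\otimes\cO_C/p\to H^i_{\ket}(X,\cO^+/p)$$
is an almost isomorphism.
\end{thm}

In particular, the maximal pro-$p$ quotient of $\pi_1(U)$ is finitely generated. A connected finite \'etale cover of $U$ is again almost proper. It has a compactification mapping to $X$, which can be chosen equivariant when the cover is Galois.

\begin{thm}[{\cite[Propositions 5.15, 5.21, 5.25, Lemma 5.16 and Theorem 5.20]{Shao}}]\label{shao}
Let $\nu:X_{\proket}\to X_{\et}$ be the natural map. There are isomorphisms $R^i\nu_*\hO\simeq\Omega^i_X(\log D)$, compatible with products, under which the Kummer class of a local unit $u$ goes to $\dlog u$. The complex $R\nu_*\hO$ is the direct sum of its shifted cohomology sheaves. Every global section of $\Omega^i_X(\log D)$ is closed.
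\end{thm}

Put $H(U)=H^1_{\et}(U,\Z_p)=\Hom(\pi_1(U),\Z_p)$. The two theorems give an exact sequence
$$0\to H^1(X,\cO_X)\to H(U)\otimes C\xrightarrow{\HT}H^0(X,\Omega^1_X(\log D))\to0.$$
The map $\HT$ is compatible with pullback, and $x\cup y=0$ implies $\HT(x)\wedge\HT(y)=0$.

The submodule $H(X)\subset H(U)$ is saturated, because $\pi_1(U)\to\pi_1(X)$ is surjective. Moreover $H(X)\otimes C$ contains $H^1(X,\cO_X)$. Hence
\begin{equation}\label{unram}
v\in H(U)\ \text{and}\ \HT(v)=0\quad\Longrightarrow\quad v\in H(X).
\end{equation}

\subsection{Families of characters}

A \emph{character} is a homomorphism $\chi:\pi_1(U)\to1+\mathfrak m$. It factors through the maximal abelian pro-$p$ quotient $\Gamma$ of $\pi_1(U)$, which is a finitely generated $\Z_p$-module.

A saturated submodule $V\subset H(U)$ defines a torsion-free quotient $\Gamma_V=\Hom(V,\Z_p)$ of $\Gamma$. We call $V$ topological if $\pi_1(U)\to\Gamma_V$ is. Let $T_V$ be the group of characters of $\Gamma_V$, and regard the elements of the noetherian domain $\Lambda_V=\Z_p[[\Gamma_V]]$ as functions on $T_V$. A subset of $T_V$ is \emph{dense} if no non-zero element of $\Lambda_V$ vanishes on it. For example, the characters of finite order are dense.

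\begin{lem}\label{subgroup}
For every group $\Theta$ of characters there is a saturated $V\subset H(U)$ such that $\Theta\cap T_V$ has finite index in $\Theta$ and is dense in $T_V$.
\end{lem}

\begin{proof}
Let $N\subset\Gamma$ be the common kernel of $\Theta$, and let $V$ be the annihilator of $N$. Then $\Gamma_V$ is the quotient of $\Gamma/N$ by its finite torsion subgroup. So $\Theta_0=\Theta\cap T_V$ has some finite index $m$ in $\Theta$.

If $\Theta_0$ kills $\gamma\in\Gamma$, then $m\gamma\in N$. Thus $\Theta_0$ separates the points of $\Gamma_V$. By the $p$-adic Stone--Weierstrass theorem \cite{Kap}, its $C$-span is uniformly dense in the continuous functions $\Gamma_V\to C$. An element of $\Lambda_V$ is a measure on $\Gamma_V$, so it is zero if it vanishes on $\Theta_0$.
\end{proof}

For a character $\chi$ and a saturated submodule $V\neq0$, set
$$h(\chi)=\dim_CH^1(\pi_1(U),C(\chi)),\qquad h(V)=\min\{h(\chi):\chi\in T_V,\ \chi\neq1\}.$$
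If $\chi$ has finite order, let $U_\chi\to U$ be the associated cyclic cover. Restriction identifies $H^1(\pi_1(U),C(\chi))$ with an eigenspace $H_\chi\subset H(U_\chi)\otimes C$ for the Galois group. It consists of those $x$ with $x(\gamma\delta\gamma^{-1})=\chi(\gamma)x(\delta)$.

\begin{lem}\label{generic}
Let $V\subset H(U)$ be saturated and non-zero.

(i) We have $h(1)\geq h(V)$. There is a non-zero $\lambda\in\Lambda_V$ such that $\lambda(\chi)\neq0$ implies $\chi\neq1$ and $h(\chi)=h(V)$.

(ii) Let $\chi\in T_V$ be non-trivial of finite order, with $h(\chi)=h(V)$. Then $\HT(v)\wedge\HT(x)=0$ on $U_\chi$ for all $v\in V$ and $x\in H_\chi$.
\end{lem}

\begin{proof}
Present the maximal pro-$p$ quotient of $\pi_1(U)$ as a quotient of a free pro-$p$ group $F_n$ of rank $n$. Let $\partial:F_n\to\Lambda_V^n$ be the cocycle sending the generators to the standard basis. The submodule generated by the images of the relations is finitely generated. Let $J$ be a matrix whose rows generate it.

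Let $R$ be $C$ or $C[\epsilon]/(\epsilon^2)$, and let $\psi:\Gamma_V\to R^\times$ be continuous. A cocycle with values in $R(\psi)$ defines a homomorphism to the affine group of $R$ with pro-$p$ image. Such cocycles are therefore identified with $\ker J(\psi)\subset R^n$.

For $\chi\in T_V$, this kernel has dimension $h(\chi)+1$ if $\chi\neq1$, and $h(1)$ if $\chi=1$. Let $r$ be the rank of $J$ over the fraction field of $\Lambda_V$. Then $h(V)=n-r-1$ and $h(1)\geq n-r$. For $\lambda$ take the product of a non-zero $r\times r$ minor with a non-zero element of the augmentation ideal. This proves (i).

For (ii) we may work over the finite extension $E$ of $\Q_p$ generated by the values of $\chi$. Put $\psi=\chi\cdot(1+\epsilon v)$. The matrix $J(\psi)$ has an invertible $r\times r$ minor, and all its larger minors vanish. Hence $\ker J(\psi)\to\ker J(\chi)$ is surjective.

So a cocycle $x$ for $\chi$ lifts to a cocycle $x+\epsilon y$ for $\psi$. On $\pi_1(U_\chi)$ the cocycle identity gives
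$$y(\gamma\delta)-y(\gamma)-y(\delta)=v(\gamma)x(\delta).$$
Thus $v\cup x$ vanishes in $H^2(\pi_1(U_\chi),E)$, and hence in $H^2_{\et}(U_\chi,\Z_p)\otimes E$.
\end{proof}

\subsection{Characters and line bundles}

For a character $\chi$ of $\pi_1(X)$, let $\hO^+(\chi)$ and $\hO(\chi)$ be the corresponding twists of the structure sheaves on $X_{\proet}$. For a line bundle $L$ on $X$, write $\chi\sim L$ if $\hO(\chi)\simeq L\otimes\hO$. This relation is compatible with tensor products and pullbacks. If $\chi$ has finite order, \'etale descent gives a line bundle $L_\chi$ with $\chi\sim L_\chi$.

\begin{lem}\label{compare}
Suppose that $\chi\sim L$, and view $\chi$ as a character of $\pi_1(U)$. Then
$$h(\chi)=\dim H^1(X,L)+\dim H^0(X,L\otimes\Omega^1_X(\log D)).$$
If $L$ is trivial, then $\chi=1$.
\end{lem}

\begin{proof}
Let $M_\chi$ be the derived limit over $n$ of the cones of
$$R\Gamma_{\ket}(X,\cO_C(\chi)/p^n)\to R\Gamma_{\ket}(X,\cO^+(\chi)/p^n).$$
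By Theorem \ref{dllz}, $M_1$ is almost zero. By compactness, $\chi\equiv1$ modulo some non-zero $\varpi\in\mathfrak m$. Then $M_\chi/\varpi\simeq M_1/\varpi$, so the derived complete complex $M_\chi$ is almost zero as well.

Invert $p$. For $i\leq1$ we obtain
$$H^i(\pi_1(U),C(\chi))\simeq H^i_{\proket}(X,\hO(\chi))\simeq H^i_{\et}(X,L\otimes R\nu_*\hO).$$
The case $i=1$ and the splitting in Theorem \ref{shao} give the formula. The case $i=0$ gives the last assertion.
\end{proof}

\begin{lem}\label{character}
Let $\fX$ be a formal model of $X$, and let $\cL$ be a line bundle on $\fX$ whose restriction to $\fX_k$ has $p$-power order. Then $\cL\otimes\hO^+\simeq\hO^+(\chi)$ for some character $\chi$ of $\pi_1(X)$.
\end{lem}

\begin{proof}
Some $p$-power of $\cL$ is trivial on $\fX_k$, hence trivial modulo some $\varpi\in\mathfrak m$. A higher power $\cL^{p^m}$ then has transition functions $\exp(a_{ij})$, where $(a_{ij})$ is a \v Cech cocycle in $p^2\cO_{\fX}$.

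The map $H(X)\otimes\cO_C\to H^1_{\proet}(X,\hO^+)$ is an almost isomorphism. So the class of $(pa_{ij})$ comes from a homomorphism $b:\pi_1(X)\to\cO_C$. Put $N=p^{m+3}$ and apply $\exp(p^2\,\cdot):\hO^+\to\hO^{+\times}$. After fixing the sign of $b$, we get
$$\cL^N\otimes\hO^+\simeq\hO^+(\exp(p^2b)).$$

The character $\exp(p^2b)$ factors through a free $\Z_p$-module, so it has an $N$-th root $\psi$. The invertible module $\cL\otimes\hO^+(\psi^{-1})$ has trivial $N$-th power. By the Kummer sequence for $\hO^{+\times}$, it is induced by a $\mu_N$-torsor, that is, by a character $\psi'$ of finite order. Take $\chi=\psi\psi'$.
\end{proof}

\section{The kernel of the Hodge--Tate map}

Let $X$ be smooth, proper and connected. A saturated $V\subset H(X)$ is \emph{\'etale over} a formal model $\fX$ if, for every $n$, the associated $\Gamma_V/p^n$-torsor on $X$ extends to an \'etale torsor on $\fX$. We show that this holds for some $\fX$ whenever $\HT(V)=0$.

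\subsection{Local study}

For any smooth rigid variety $A$, the isomorphism $R^1\nu_*\hO\simeq\Omega^1$ defines a functorial map $\HT:H^1_{\et}(A,\Z_p)\to\Omega^1(A)$.

If $A$ is affinoid, this map has bounded image. Indeed, it factors through $H^1_{\proet}(A,\hO^+)$, and we may pass to a finite cover by affinoids with toric charts. On such an affinoid, a class is given by a cocycle for the Galois group of the toric perfectoid cover. Its image is obtained by applying a continuous projection to the values of the cocycle on the generators; see \cite[Lemmas 4.5 and 5.5]{Sch}.

\begin{lem}\label{local}
Let $Q$ be the formal fiber of a closed point of a strictly semistable formal scheme over $\cO_C$. If $v\in H^1_{\et}(Q,\Z_p)$ and $\HT(v)=0$, then $v=0$.
\end{lem}

\begin{proof}
The space $Q$ is the product of an open polydisc with a domain
$$\{t\in\mathbb G_m^r:\ |t_i|<1,\ |t_1\cdots t_r|>|a|\}.$$
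Let $A\subset A'\subset Q$ be products of closed annuli and closed discs, with $A$ in the interior of $A'$. We first show that $v|_A=0$.

We have $\Pic(A')=0$ by \cite[Theorem 3.25]{vdP}. So on $A'$ the class $v$ agrees modulo $p^n$ with the Kummer class of a unit $u_n$. By the boundedness above, $\dlog u_n\to0$ in $\Omega^1(A')$.

Write $u_n=c_nt^{m_n}(1+g_n)$ with $c_n\in C^\times$, $m_n\in\Z^r$ and $\|g_n\|<1$. Let $l_n$ be the Laurent series $\log(1+g_n)$ with its constant term removed. Then
$$\dlog u_n=\sum_im_{n,i}\frac{dt_i}{t_i}+dl_n.$$
Comparing coefficients shows that $m_n\to0$ $p$-adically and $dl_n\to0$ on $A'$. Termwise integration gives $l_n\to0$ on the smaller domain $A$.

For large $n$, the function $u_nt^{-m_n}\exp(-l_n)$ is defined on $A$ and has zero differential, so it is constant. For each $j$, therefore, $u_n$ is a $p^j$-th power on $A$ once $n$ is large. Thus $v|_A=0$.

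It follows that each finite cover defined by $v$ splits over the preimage of every small box under $(\log|t_i|)_i:Q\to\mathbb R^r$. These preimages are connected. So the cover is pulled back from a covering space of the image, which is an open simplex. Hence it splits.
\end{proof}

\subsection{Extension over a formal model}

\begin{prop}\label{etale}
Let $V\subset H(X)$ be saturated with $\HT(V)=0$. Then $V$ is \'etale over a formal model $\fX$ with reduced special fiber. One can choose $\fX$ to dominate any given model.
\end{prop}

\begin{proof}
By altered local uniformization \cite[Theorem 3.4.1]{Tem17}, there is a surjective \'etale map $X'\to X$ with $X'$ quasi-compact and having a strictly semistable model $\fX'$. By flattening \cite[Section 5]{BL}, this map has a flat model $\fX''\to\fX$ with $\fX''$ dominating $\fX'$. The model is then quasi-finite and surjective. After a base change, $\fX$ has reduced special fiber and dominates the given model.

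Let $x\in\fX_k$ be a closed point and $x''$ a point above it. The formal fiber $]x[$ is connected, by \cite[Satz 6.1]{Bos}. A quasi-finite map is finite near $x''$ after an \'etale base change, so $]x''[\ \to\ ]x[$ is finite \'etale.

The space $]x''[$ lies in a formal fiber of $\fX'$. By Lemma \ref{local}, the $\Gamma_V$-torsor is trivial on it. Its monodromy group on $]x[$ is therefore finite, and hence trivial, since $\Gamma_V$ is torsion-free.

Now let $Y\to X$ be the cover with group $\Delta=\Gamma_V/p^n$. Let $\operatorname{Spf}R^\circ\subset\fX$ be an affine open, and let $R'$ be the affinoid algebra of its preimage in $Y$. The formal fibers of $\operatorname{Spf}R'^\circ$ over $x$ are connected, so they are the connected components of the preimage of $]x[$. We have just seen that $\Delta$ permutes these freely.

Thus $\Delta$ acts freely on the maximal ideals of $R'^\circ$, with ring of invariants $R^\circ$. By \cite[Theorem 1.3]{CHR}, the map $R^\circ\to R'^\circ$ is an \'etale $\Delta$-torsor. These torsors glue.
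\end{proof}

\begin{lem}\label{curve}
Suppose that $V$ is \'etale over $\fX$ and is not topological. Then there are a smooth projective connected curve $Z$, a morphism $Z\to\fX_k$ and a class $v\in V$ with $v|_Z\neq0$.
\end{lem}

\begin{proof}
Choose $v\in V$ which is non-zero on the decomposition group of some Berkovich point, and let $x\in\fX_k$ be the reduction of that point. Then $v$ is non-zero on $\operatorname{Spec}k(x)$.

Let $Y$ be a normal projective variety mapping birationally onto the closure of $x$. Some finite quotient of $v|_Y$ defines a non-trivial irreducible cover of $Y$. By Bertini's irreducibility theorem, the cover stays irreducible over a general complete intersection curve in $Y$. Take for $Z$ the normalization of this curve.
\end{proof}

\section{The closure theorem}

This section contains our substitute for Hodge symmetry and the two consequences that we will use.

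\subsection{Statement and proof}

\begin{defn}
A subset $\Sigma\subset\Pic(X)$ is \emph{closed} if the following holds for every rigid variety $P$ and every line bundle on $X\times P$: the points of $P(C)$ over which the bundle belongs to $\Sigma$ form a Zariski closed set.
\end{defn}

By semicontinuity, a lower bound on a sum of numbers $\dim H^i(X,L\otimes E_i)$, for fixed vector bundles $E_i$, is a closed condition on $L$. Triviality of $L$ is also closed, since it means that both $L$ and $L^{-1}$ have non-zero sections.

\begin{thm}\label{closure}
Let $X$ be smooth, proper and connected. Let $V\subset H(X)$ be saturated and not topological, with $\HT(V)=0$. Let $\Sigma\subset\Pic(X)$ be a closed subset containing $L_\chi$ for every $\chi\in T_V$ of finite order. Then there is a saturated $V'\subset H(X)$ containing $V$ such that

(i) $\HT(V')\neq0$;

(ii) the characters $\chi\in T_{V'}$ with $\chi\sim L$ for some $L\in\Sigma$ are dense in $T_{V'}$.
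\end{thm}

\begin{proof}
Choose $\fX$ as in Proposition \ref{etale}, and then $Z$ and $v$ as in Lemma \ref{curve}.

\emph{Step 1: a group of line bundles contained in $\Sigma$.} The model $\fX$ is proper and flat, has a section, and has reduced connected special fiber. So the Picard functor of $\fX\otimes\cO_C/p^n$ is an algebraic space locally of finite presentation \cite[Tag 0D2C]{Stacks}, and it carries a universal bundle. It is a scheme, because its reduction is one.

The identity components form a formal group scheme $\fP$ over $\cO_C$, topologically of finite presentation. Let $P$ be its generic fiber. The $\Gamma_V/p^n$-torsors on $\fX$ define homomorphisms
$$V\otimes\mu_{p^n}=\underline{\Hom}(\Gamma_V/p^n,\mathbb G_m)\to\fP.$$

Let $B\subset P$ be the reduced Zariski closure of the images of the $C$-points, for all $n$. It is the closure of a subgroup, hence a subgroup. Since $\Sigma$ is closed, all line bundles on $X$ parametrized by $B(C)$ belong to $\Sigma$.

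Let $\fB\subset\fP$ be the flat closure of $B$. This is a closed formal subgroup. By flatness, the maps $V\otimes\mu_{p^n}\to\fP$ factor through $\fB$, and $\fB(\cO_C)\to\fB(k)$ is surjective.

\emph{Step 2: torsion points in the special fiber.} Let $\rho:\fB_k\to\Pic^0_Z$ be the restriction map. We claim that
\begin{equation}\label{infinite}
\rho\bigl(\fB(k)[p^\infty]\bigr)\ \text{is infinite.}
\end{equation}
We use the isomorphism $H^1_{\et}(Z,\Z/p^n)\simeq\Hom(\mu_{p^n},\Pic_Z)$ of \cite[Proposition 6.2.1]{Ray70}. Under it, the restriction of $\rho$ to $v\otimes\mu_{p^n}$ corresponds to $v|_Z$ modulo $p^n$. As $v|_Z\neq0$, the kernels of these maps have bounded order.

The image of $\rho$ therefore contains copies of $\mu_{p^n}$ for all $n$. So does its reduced identity component $A$, since the quotient by $A$ is finite. Thus the abelian variety $A$ has positive $p$-rank, and $A(k)[p^\infty]$ is an infinite divisible group.

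For large $e$, multiplication by $p$ is surjective on $G=p^e(\fB_k)^0_{\mathrm{red}}$. So $G$ is semi-abelian, and it maps onto $A$. The kernel of $G(k)\to A(k)$ has a divisible subgroup of some finite index $c$.

Given $a\in A(k)[p^n]$, lift it to $g\in G(k)$. Then $p^ncg=p^ng'$ for some $g'$ in the kernel. Hence $cg-g'$ is a $p^n$-torsion lift of $ca$. This proves (\ref{infinite}).

\emph{Step 3: construction of $V'$.} Let $\Theta$ be the group of characters $\chi$ of $\pi_1(X)$ such that $\hO^+(\chi)\simeq\cL\otimes\hO^+$ for some $\cL\in\fB(\cO_C)$. By Lemma \ref{subgroup}, there is a saturated $V'$ such that $\Theta\cap T_{V'}$ is dense in $T_{V'}$ and has finite index $m$ in $\Theta$. Step 1 gives (ii).

The torsion subgroup of $T_V$ is divisible and contained in $\Theta$, so it lies in $T_{V'}$. Hence $V\subset V'$.

\emph{Step 4: proof of (i).} Suppose that $\HT(V')=0$. By Proposition \ref{etale}, $V'$ is \'etale over a model $\fX'\to\fX$ with reduced special fiber.

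Let $\psi\in T_{V'}$. Modulo each $p^n$ it factors through a finite quotient of $\Gamma_{V'}$. So \'etale descent gives a line bundle $\cO_{\fX'}(\psi)$ on $\fX'$, whose pullback to $\hO^+$ is $\hO^+(\psi)$. This bundle is trivial on $\fX'_k$, because $\psi\equiv1\pmod{\mathfrak m}$.

Lift an arbitrary element of $\fB(k)[p^\infty]$ to $\cL\in\fB(\cO_C)$. Let $\chi\in\Theta$ be given by Lemma \ref{character}. Then $\chi^m\in T_{V'}$, and
$$\cL^m\otimes\hO^+\simeq\cO_{\fX'}(\chi^m)\otimes\hO^+.$$
The direct image of $\hO^+$ on $\fX'$ is $\cO_{\fX'}$. Therefore $\cL^m|_{\fX'}\simeq\cO_{\fX'}(\chi^m)$, and $\cL^m$ is trivial on $\fX'_k$.

The map $\fX'_k\to\fX_k$ is proper and surjective. So there is a finite cover $Z'\to Z$ of smooth projective curves such that $Z'\to\fX_k$ lifts to $\fX'_k$. Taking norms, we see that $\cL|_Z$ is killed by $m\deg(Z'/Z)$. This integer does not depend on $\cL$, which contradicts (\ref{infinite}).
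\end{proof}

\subsection{Two applications}

Let $U$ be an almost proper variety with compactification $(X,D)$.

\begin{cor}\label{enlarge}
Let $V\subset H(U)$ be saturated and not topological. Then there is a saturated $V'\supset V$ with $\HT(V')\neq0$ and $h(V')=h(V)$.
\end{cor}

\begin{proof}
We may assume $\HT(V)=0$, so that $V\subset H(X)$ by (\ref{unram}). Set
$$\Sigma=\{L:\ \dim H^1(X,L)+\dim H^0(X,L\otimes\Omega^1_X(\log D))\geq h(V)\}.$$
By Lemmas \ref{generic}(i) and \ref{compare}, Theorem \ref{closure} applies. It gives $V'$ such that $h(\chi)\geq h(V)$ on a dense subset of $T_{V'}$. By Lemma \ref{generic}(i), $h(V')\geq h(V)$. The opposite inequality holds because $T_V\subset T_{V'}$.
\end{proof}

\begin{cor}\label{eigen}
Let $\tau$ be an automorphism of $(X,D)$ of order $p$. Let $W\subset H(U)$ be the kernel of $1+\tau^*+\dots+(\tau^*)^{p-1}$. If $W$ is not topological, then $\HT(W)\neq0$.
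\end{cor}

\begin{proof}
Suppose that $\HT(W)=0$, so that $W\subset H(X)$. Apply Theorem \ref{closure} to $W$ and to the closed set
$$\Sigma=\Bigl\{L:\ \bigotimes_{i=0}^{p-1}(\tau^i)^*L\ \text{is trivial}\Bigr\}.$$
By the last assertion of Lemma \ref{compare}, we have $\prod_i(\tau^i)^*\chi=1$ for a dense set of $\chi\in T_{V'}$.

For $\gamma\in\Gamma$, let $\delta\in\Gamma_{V'}$ be the image of $\sum_i\tau^i_*\gamma$. Then $[\delta]-1\in\Lambda_{V'}$ vanishes on a dense set, so $\delta=0$. This means that $V'\subset W$, contradicting $\HT(V')\neq0$.
\end{proof}

\section{Pencils}

We now pass from differential forms to fibrations. The arguments of this section are rigid analytic versions of classical ones. Throughout, $U$ is an almost proper variety with compactification $(X,D)$.

Let $g$ be a non-constant meromorphic function on $X$. Resolving its graph and taking the Stein factorization gives a smooth modification $\widetilde X\to X$ and a morphism $f:\widetilde X\to\overline S$. Here $\overline S$ is a smooth projective curve and $f$ has connected fibers. Let $\widetilde U\subset\widetilde X$ be the preimage of $U$.

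In characteristic zero, $f$ is constant on each component of its critical locus. So all but finitely many fibers are smooth and irreducible. Only finitely many of these can lie in a given proper Zariski closed subset. Hence, for almost all $s\in\overline S(C)$, the space $\Phi_s=f^{-1}(s)\cap\widetilde U$ is an almost proper variety.

We call these spaces the \emph{members} of $g$. A property holds for a \emph{very general} member if it holds with countably many exceptions; note that $C$ is uncountable. The image of $\pi_1(\Phi_s)$ in $\pi_1(U)$ does not change when $\Phi_s$ is replaced by a dense Zariski open subset. In particular it does not depend on $\widetilde X$.

\subsection{A twisted Castelnuovo--de Franchis lemma}

\begin{lem}\label{cdf}
Let $\eta\in H^0(X,\Omega^1_X(\log D))$ be non-zero, and let $\chi_1,\chi_2,\dots$ be non-trivial characters of finite order. Suppose that for each $n$ there is a non-zero $\omega_n\in\HT(H_{\chi_n})$ with $\omega_n\wedge\eta=0$. Then there is a non-constant meromorphic function $g$ on $X$ such that all the $\chi_n$ are trivial on a very general member of $g$.
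\end{lem}

\begin{proof}
Write $\omega_n=g_n\eta$, with $g_n$ meromorphic on an equivariant compactification of $U_{\chi_n}$. The Galois group multiplies $g_n$ by a faithful character. So $g_n$ is non-constant, and a power of it descends to $X$. Both forms are closed by Theorem \ref{shao}, whence $dg_n\wedge\eta=0$.

Let $g$ be a power of $g_1$ which descends to $X$. Then $dg_n\wedge dg=0$ for every $n$. For almost all members $\Phi$ of $g$, the function $g_n$ is therefore a non-zero constant on each component of the preimage of $\Phi$ in the cover. The Galois group must permute these components freely. Thus the cover splits over $\Phi$.
\end{proof}

\subsection{The monodromy of a member}

Curve groups are torsion-free, and their open subgroups are curve groups. We also need the following fact.

\begin{thm}[{\cite[Theorem 1.5]{MT}}]\label{elastic}
A finitely generated closed normal subgroup of a curve group is trivial or open.
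\end{thm}

Fix a surjection $\varphi:\pi_1(U)\to F$ onto a curve group, and a function $g$ as above. For a finite quotient $\Delta$ of $F$, let $Y_\Delta\to\widetilde U$ be the associated connected cover. Choose a smooth proper equivariant compactification of $Y_\Delta$ mapping to $\widetilde X$, and let $S_\Delta\to\overline S$ be the Stein factorization of its map to $\overline S$. Then $\Delta$ acts on $S_\Delta$ with quotient $\overline S$.

\begin{lem}\label{normal}
For a very general member $\Phi$ of $g$, the group $N(g)=\varphi(\pi_1(\Phi))$ is normal in $F$ and independent of $\Phi$. It is trivial or open.
\end{lem}

\begin{proof}
For almost all $s$, the components of the preimage of $\Phi_s$ in $Y_\Delta$ correspond to the points of $S_\Delta$ over $s$. The stabilizer of a general point of $S_\Delta$ is the kernel of the action of $\Delta$. So this kernel is the image of $\pi_1(\Phi_s)$ in $\Delta$.

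There are countably many $\Delta$, which proves the first assertion. By Theorem \ref{dllz} applied to $\Phi$, the pro-$p$ group $N(g)$ is finitely generated. Now apply Theorem \ref{elastic}.
\end{proof}

\begin{prop}\label{factor}
Suppose that $N(g)=1$.

(i) The map $f$ descends to a morphism from $U$ onto a hyperbolic curve $S\subset\overline S$, and $\varphi$ factors through $\pi_1(S)$.

(ii) If also $N(g')=1$, then $dg\wedge dg'=0$.
\end{prop}

\begin{proof}
By the proof of Lemma \ref{normal}, each $S_\Delta\to\overline S$ is Galois with group $\Delta$. We make the following observation.

\smallskip
$(*)$ Let $E$ be an irreducible proper variety. A non-constant map $E\to\overline S$ cannot lift to every $S_\Delta$, even over dense Zariski open subsets of $E$.
\smallskip

Indeed, we may take $E$ normal. Then a lift extends to $E$ and factors through the Stein factorization $S_E$ of $E\to\overline S$. This gives $|\Delta|\leq\deg(S_E/\overline S)$, which is impossible for all $\Delta$ since $F$ is infinite.

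Every $Y_\Delta$ splits over a very general member of $g'$. By $(*)$, the function $g$ is constant on such a member. This proves (ii).

Every $Y_\Delta$ also splits over each fiber of $\widetilde U\to U$. These fibers are proper and connected, so $f$ is constant on them by $(*)$. Since $U$ is normal, $f$ descends to $U$. Its image $S$ is the complement of a finite subset of $\overline S$.

Let $s\in S(C)$, and let $\mu$ be the multiplicity of a component of the divisor $f^{-1}(s)\subset U$. The covers of $U$ defined by $\varphi$ are \'etale, so the ramification index of $S_\Delta$ over $s$ divides $\mu$. The inertia groups at a compatible system of points over $s$ have surjective transition maps. Their limit is thus a finite subgroup of $F$, and so is trivial.

Hence all the $S_\Delta$ are \'etale over $S$. The equivariant map $Y_\Delta\to\widetilde U\times_{\overline S}S_\Delta$ is then a map of $\Delta$-torsors, hence an isomorphism. As $\pi_1(\widetilde U)\to\pi_1(U)$ is surjective, $\varphi$ factors through $\pi_1(S)$. In particular $\pi_1(S)$ is not abelian, so $S$ is hyperbolic.
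\end{proof}

\begin{lem}\label{descent}
Let $U'\to U$ be the cover defined by an open subgroup of $F$. Suppose that a compactification of $U'$ mapping to $X$ carries a non-constant meromorphic function $g'$ with $N(g')=1$. Then $X$ carries a non-constant meromorphic function $g$ with $N(g)=1$.
\end{lem}

\begin{proof}
Pulling a function back to the cover defined by an open subgroup $F'$ replaces its group $N$ by $N\cap F'$. We may therefore assume that $U'\to U$ is Galois, with an equivariant compactification.

Every Galois conjugate $\sigma^*g'$ satisfies $N(\sigma^*g')=1$. By Proposition \ref{factor}(ii), $d(\sigma^*g')\wedge dg'=0$. One of the elementary symmetric functions of the conjugates is non-constant; call it $g$. It descends to $X$ and satisfies $dg\wedge dg'=0$.

On $U'$, the functions $g$ and $g'$ thus have the same very general members, up to shrinking. Hence $N(g)\subset F$ is finite, and therefore trivial.
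\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{main}}

We begin with a lemma on curve groups.

\begin{lem}\label{free}
Let $F$ be a curve group and $\gamma\in F$ a non-trivial element. There are an open subgroup $F'\subset F$, conjugates $a,b\in F'$ of $\gamma$, and a homomorphism from $F'$ to the free pro-$p$ group $F_2$ of rank two which sends $a,b$ to a basis.
\end{lem}

\begin{proof}
Let $H\subset F$ be closed and finitely generated. Its Frattini quotient is finite, and it is the limit of the Frattini quotients of the open subgroups containing $H$. So it injects into one of them.

Apply this first to the subgroup generated by $\gamma$. We may then assume that $\gamma$ is non-zero in the Frattini quotient of $F$. If $F$ is a surface group with standard generators $x_i,y_i$, then $\gamma$ survives in one of the two free quotients obtained by killing all the $x_i$ or all the $y_i$. So we may assume that $F$ is free.

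Some conjugate $\gamma'$ does not commute with $\gamma$. Otherwise the closed normal subgroup generated by $\gamma$ would be abelian, hence isomorphic to $\Z_p$, contrary to Theorem \ref{elastic}. Now take for $H$ the closed subgroup generated by $\gamma$ and $\gamma'$. These two elements become part of a basis of an open subgroup $F'$, and we kill the other basis elements.
\end{proof}

Assume that $\varphi$ is not topological, and choose $\gamma\neq1$ in the image of a decomposition group. Apply Lemma \ref{free}, and let $U'\to U$ be the cover defined by $F'$. Both $a$ and $b$ are images of elements of decomposition groups of $U'$. We use the same letters for the resulting basis of $F_2$.

\emph{An untwisted form.} Let $v\in H(U')$ be pulled back from $F_2$, with $v(a)=0$ and $v(b)=1$. The submodule $V=\Z_pv$ is saturated and not topological. Corollary \ref{enlarge} gives $V'\supset V$ with $h(V')=h(V)$, and a class $v'\in V'$ with
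$$\eta=\HT(v')\neq0.$$
A non-zero element of $\Lambda_V\simeq\Z_p[[t]]$ has finitely many zeros. By Lemma \ref{generic}(i), for all large $n$, every $\chi\in T_V$ of order $p^n$ satisfies $h(\chi)=h(V)=h(V')$.

\emph{Twisted forms.} Let $U_n\to U'$ be the cyclic cover defined by $v$ modulo $p^n$, and let $\tau$ be an element of order $p$ in its Galois group. Define $W_n\subset H(U_n)$ as in Corollary \ref{eigen}. Then $W_n\otimes C$ is the sum of the eigenspaces $H_\chi$ for $\chi\in T_V$ of order exactly $p^n$.

The kernel of $v:F_2\to\Z/p^n$ is free on $b^{p^n}$ and the elements $a_i=b^iab^{-i}$, for $0\leq i<p^n$. Define a homomorphism $w$ from this kernel to $\Z_p$ by
$$w(a_0)=1,\qquad w(a_{p^{n-1}})=-1,\qquad w=0\ \text{on the other basis elements}.$$
Its pullback to $U_n$ lies in $W_n$. It is not topological, because $a_0=a$ comes from a decomposition group of $U_n$.

By Corollary \ref{eigen}, $\HT(W_n)\neq0$. So there are $\chi_n\in T_V$ of order $p^n$ and a non-zero form $\omega_n\in\HT(H_{\chi_n})$. For large $n$, Lemma \ref{generic}(ii) applied to $V'$ gives $\eta\wedge\omega_n=0$.

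\emph{The fibration.} Lemma \ref{cdf} gives a function $g'$ on a compactification of $U'$ such that $\chi_n$ is trivial on $N(g')$ for all large $n$. Hence $v$ vanishes on $N(g')$, and this group is not open. By Lemma \ref{normal} it is trivial.

Lemma \ref{descent} now gives a function $g$ on $X$ with $N(g)=1$, and Proposition \ref{factor}(i) gives the required fibration. \qed

\begin{rem}\label{schottky}
The $p$-adic version of Nori's Schottky threefolds \cite{Nori} shows why topological quotients must be excluded. Take four lines $\ell_1^\pm,\ell_2^\pm$ in $\mathbb P^3$ with pairwise disjoint reductions. Let $\gamma_i$ act by $1$ on the plane in $C^4$ underlying $\ell_i^+$, and by $p^2$ on the plane underlying $\ell_i^-$.

By ping-pong, $\gamma_1$ and $\gamma_2$ generate a free group. A fundamental domain is the complement of the four open tubes of radius $|p|$. The quotient $X$ of the union of its translates is smooth and proper, and $\pi_1(X)$ has a topological surjection onto $F_2$.

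The fundamental domain contains every line whose reduction misses the four given ones. Such lines through a fixed point sweep out an open set. A map from $X$ to a hyperbolic curve contracts them, and is therefore constant.
\end{rem}

\subsection{Proof of Theorem \ref{mainproj}}

Here, and only here, we use the rigid analytic Picard variety. If a smooth proper $X$ has projective reduction, then $\Pic^0_X$ is an abeloid variety, that is, a smooth proper connected rigid group. This is \cite[Theorem 1.1]{Li}, as used in \cite[Sections 3 and 4]{HL}, where representability is taken from Warner's work.

We claim that for such an $X$, Theorem \ref{closure} holds with ``not topological'' replaced by ``non-zero''. By Proposition \ref{etale}, the bundles $L_\chi$ belong to the family $\cO_{\fX}(\chi)$ parametrized by the open polydisc $T_V$. So they lie in $\Pic^0_X$. They form a non-zero divisible group, whose Zariski closure is a non-zero abeloid subvariety $B$ with $B(C)\subset\Sigma$.

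The Poincar\'e bundle defines a morphism $\alpha:X\to B^\vee$, and pullback along $\alpha$ is the inclusion of $B=\Pic^0_{B^\vee}$ in $\Pic^0_X$. Let $V'$ be the saturation of $\alpha^*H(B^\vee)$. Then $\chi\mapsto L_\chi$ identifies the characters of finite order in $T_{V'}$ with $B(C)[p^\infty]$. This gives $V\subset V'$ and condition (ii). The span of $\HT(V')$ is $\alpha^*H^0(B^\vee,\Omega^1)$, which is non-zero because $\alpha$ is not constant. The claim follows.

Consequently, Corollaries \ref{enlarge} and \ref{eigen} hold for all non-zero $V$ and $W$ when the compactification has projective reduction.

A finite Kummer \'etale cover of a compactification descends to a finite extension of $K$. Projective reduction is preserved by finite covers and by blow-ups, since these extend to finite and to projective morphisms of formal models. So all the compactifications in the proof of Theorem \ref{main} can be chosen with projective reduction. That proof now works starting from any $\gamma\neq1$ in $F$. \qed

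\subsection{Proofs of the corollaries}

We use one elementary remark. If the fundamental group of a smooth proper curve $S$ surjects onto a free pro-$p$ group of rank $g$, then $H^1(S,\mathbb F_p)$ contains an isotropic subspace of dimension $g$. So $S$ has genus at least $g$.

\begin{proof}[Proof of Corollary \ref{SB}]
In (i) we may assume, by Stein factorization, that the fibers are connected. The map on fundamental groups is then surjective, which gives (ii). Clearly (ii) implies (iii).

Assume (iii). If $X$ has good reduction, its Berkovich space is contractible by \cite[Theorem 5.2]{Ber99}. So the surjection is not topological, and Theorem \ref{main} applies. If $X$ has projective reduction, Theorem \ref{mainproj} applies. In both cases the remark gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{lift}]
Let $\fX$ be the model, and suppose first that $\sigma\geq2$. By Shafarevich's theorem, the maximal pro-$p$ quotient $F_\sigma$ of $\pi_1(Z)$ is free of rank $\sigma$. Consider
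$$\varphi:\pi_1(X)\to\pi_1(\fX_k)\to F_\sigma.$$

Choose an irreducible component of $\fX_k$ dominating $Z$. There is a Berkovich point of $X$ above its generic point whose completed residue field has residue field finitely generated over $k(Z)$. The decomposition group of this point has open image in $F_\sigma$. So the image of $\varphi$ is free of finite rank at least $\sigma$, and $\varphi$ is not topological. By Theorem \ref{main} and the remark, $X$ maps onto a curve of genus at least $\sigma$.

In general, $Z$ has cyclic \'etale covers of every large prime degree for which the new part of the Jacobian is ordinary \cite[Th\'eor\`eme 4.3.1]{Ray82}. These have $p$-rank at least two. Pull such a cover back to $\fX_k$ and lift it to $\fX$. By the first case, a connected finite \'etale cover of $X$ has a non-constant meromorphic function. Some coefficient of its characteristic polynomial over $X$ is then non-constant.
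\end{proof}

\end{document}
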